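\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Gleason's theorem without boundedness]{Gleason's theorem without boundedness fails for the free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely additive, rational valued measure on the projections of a free group factor which is not the restriction of any additive function on the factor. We also show that a completely additive measure on these projections, with values in a space of measurable operators, can be unbounded and have no additive extension.
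\end{abstract}

\maketitle

\section{Introduction and Background}

Let $M$ be a von Neumann algebra, $\Proj(M)$ its set of projections, and $G$ an abelian group. By a \emph{measure} we mean a function $\mu:\Proj(M)\to G$ such that
\[
\mu(p+q)=\mu(p)+\mu(q)\qquad\text{whenever } pq=0.
\]
When $G$ is a topological vector space, $\mu$ is \emph{bounded} if its range is bounded, and \emph{completely additive} if it is additive over arbitrary orthogonal families. We call $\mu$ \emph{extendable} if
\begin{equation}\label{ext}
\sum_i e_i=\sum_j f_j\quad\Longrightarrow\quad\sum_i\mu(e_i)=\sum_j\mu(f_j)
\end{equation}
for all finite families of projections, orthogonal or not. If $G$ is a vector space over $\mathbb{Q}$, this says exactly that $\mu$ is the restriction of an additive map $M\to G$.

Gleason's theorem \cite{Gle}, in the form reached through the work of Christensen, Yeadon, and Bunce and Wright \cite{Chr,Yea,BW}, asserts that bounded complex measures extend to bounded linear functionals, provided $M$ has no type I$_2$ summand. Dorofeev \cite{Dor} proved that on a continuous algebra a completely additive complex measure is automatically bounded. Hence, on a II$_1$ factor, a measure with values in a Hausdorff locally convex space is extendable as soon as it is bounded or completely additive. Accounts of the theory are given in \cite{Dvu,Ham}, and recent variants for bounded or positive measures in \cite{Arz,BL}.

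Unbounded measures exist in abundance. The standard examples are restrictions of discontinuous additive functions, such as a state followed by a discontinuous solution of Cauchy's equation (see \cite{Dvu,Dvu96}). These examples satisfy \eqref{ext} by construction, so they leave open whether boundedness is needed for the algebraic part of Gleason's theorem:

\smallskip
\emph{Is every measure on the projections of a factor of type {\rm II}$_1$ extendable?}
\smallskip

\noindent Equivalently, does every identity between sums of projections follow from the identities which split a projection into two orthogonal pieces? This is the II$_1$ case of the problem of describing group valued measures on projection lattices, which has been studied for Hilbert space lattices in \cite{NP,HJS}. To our knowledge no measure violating \eqref{ext} has been found on any continuous von Neumann algebra. Our first main result answers the question negatively.

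\begin{theorem}\label{main1}
Let $M$ be a free group factor $L(\F_r)$, $1<r\le\infty$, or the free product of two Connes embeddable {\rm II}$_1$ factors with separable preduals. Then there are projections $e_1,\dots,e_n,f_1,\dots,f_n$ in $M$ and a measure $\nu:\Proj(M)\to\mathbb{Q}$ such that
\[
\sum_{i=1}^n e_i=\sum_{i=1}^n f_i,\qquad \sum_{i=1}^n\nu(e_i)=1,\qquad\sum_{i=1}^n\nu(f_i)=0 .
\]
\end{theorem}

Thus the two families have the same sum, but neither can be turned into the other by splitting and merging orthogonal projections. The measure $\nu$ plays the role that the Dehn invariant plays for polyhedra.

Our second main result shows that complete additivity does not restore the theorems of Gleason and Dorofeev when the range is not locally convex. Write $M^e=M\overline{\otimes}M^{\op}$, and let $L^0(M^e)$ be the $^*$-algebra of closed, densely defined operators affiliated with $M^e$, with the topology of convergence in measure.

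\begin{theorem}\label{main2}
Let $M$ be as in Theorem~\ref{main1}. There is a completely additive measure $\mu:\Proj(M)\to L^0(M^e)$ which is neither bounded nor extendable, although its restriction to each abelian von Neumann subalgebra extends to a continuous linear map.
\end{theorem}

This should be compared with the classical fact that countably additive measures on a $\sigma$-algebra, with values in a commutative $L^0$-space, are bounded \cite{Tal,KPR}.

In section~\ref{sec2} we attach a measure to every derivation $\delta:M\to L^0(M^e)$. It depends quadratically on $\delta$, and is modelled on the curvature form $\Tr(p\,dp\,dp)$ of a Grassmannian. In section~\ref{sec5} we produce an identity between sums of projections which one of these measures violates.

The argument needs derivations, defined on the whole factor, with prescribed values on free generators. Such derivations describe the first $L^2$-Betti number of Connes and Shlyakhtenko \cite{CS,Tho}. Popa and Vaes \cite{PV} proved that the continuous ones are inner, so ours must be discontinuous. Knowing no published proof of their existence, we give one in sections~\ref{sec3} and~\ref{sec4}. Bounding the size of a space of matricial microstates by the Jacobian of a polynomial relation is an idea of Jung \cite{Jun} and Shlyakhtenko \cite{Shl}. The volume estimate that we combine with it is in the spirit of Yomdin's quantitative Sard theorem \cite{Yom}.

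We now fix notation and recall the facts to be used. The trace of a finite algebra is denoted by $\tau$. For $a\in M$ put
\[
\ell(a)=a\otimes1,\qquad r(a)=1\otimes a^{\op},\qquad \ad(a)=\ell(a)-r(a).
\]
A \emph{derivation} is a complex linear map $\delta:M\to L^0(M^e)$ such that
\[
\delta(ab)=\ell(a)\delta(b)+r(b)\delta(a).
\]
It is \emph{inner} if $\delta(a)=\ad(a)\eta$ for some $\eta\in L^0(M^e)$. If $\delta$ is a derivation, so is $a\mapsto\delta(a)\xi$ for each $\xi\in L^0(M^e)$. The ring $L^0(M^e)$ is injective as a left module over itself \cite{Ber}.

A tracial von Neumann algebra $B$ \emph{has microstates} if each finite tuple of its self-adjoint elements is the limit, in mixed moments, of uniformly bounded tuples of Hermitian $N\times N$ matrices as $N\to\infty$. For algebras with separable predual this is Connes embeddability. The property passes to corners and to free products \cite{Voi98}. We regard $L(\F_m)$ as generated by free standard semicircular elements $x_1,\dots,x_m$. Finally, we use the isomorphisms
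\begin{equation}\label{comp1}
L(\F_r)\cong M_k\big(L(\F_{1+k^2(r-1)})\big),\qquad L(\F_r)*L(\F_s)\cong L(\F_{r+s})
\end{equation}
for $1<r,s\le\infty$ \cite{Voi90,Dyk,Rad}, and, for II$_1$ factors $M_1,M_2$ and $k\ge2$,
\begin{equation}\label{comp2}
M_1*M_2\cong M_k\big((M_1)_{1/k}*(M_2)_{1/k}*L(\F_{k^2-1})\big),
\end{equation}
where the subscript $1/k$ denotes a corner of trace $1/k$ \cite{DR}.

\section{Measures associated with derivations}\label{sec2}

In this section $M$ is any II$_1$ factor and $\delta:M\to L^0(M^e)$ is a derivation. For $p\in\Proj(M)$ define
\begin{equation}\label{defmu}
\mu_\delta(p)=\delta(p)^*\ad(p)\,\delta(p).
\end{equation}
We begin with a standard observation (compare \cite{Tho,PV}).

\begin{lemma}\label{abelian}
For every abelian von Neumann subalgebra $A\subseteq M$ there is $\eta\in L^0(M^e)$ such that $\delta(a)=\ad(a)\eta$ for all $a\in A$.
\end{lemma}

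\begin{proof}
We may assume that $A$ is maximal abelian. It then contains a self-adjoint element $b$ whose distribution $\sigma$ has no atoms. The joint distribution of $\ell(b)$ and $r(b)$ is $\sigma\times\sigma$, which vanishes on the diagonal. Hence $\ad(b)$ has zero kernel and is invertible in $L^0(M^e)$.

Put $\eta=\ad(b)^{-1}\delta(b)$. For $a\in A$, the equality $\delta(ab)=\delta(ba)$ gives
\[
\ad(b)\delta(a)=\ad(a)\delta(b)=\ad(b)\ad(a)\eta,
\]
and we cancel $\ad(b)$.
\end{proof}

\begin{proposition}\label{measure}
The function $\mu_\delta$ is a completely additive measure. Its restriction to each abelian von Neumann subalgebra extends to a continuous linear map. If $\delta$ is inner, then $\mu_\delta$ is extendable.
\end{proposition}

\begin{proof}
Since $\ad(p)$ is a difference of commuting projections, $\ad(p)^3=\ad(p)$. Therefore
\begin{equation}\label{inner}
\delta(p)=\ad(p)\eta\quad\Longrightarrow\quad\mu_\delta(p)=\eta^*\ad(p)\eta .
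\end{equation}
The map $a\mapsto\eta^*\ad(a)\eta$ is linear, and continuous from the norm to the measure topology. Together with Lemma~\ref{abelian}, this proves the last two assertions. It also proves finite additivity, because orthogonal projections commute.

Next,
\[
\mu_\delta(p)=|\ell(p)\delta(p)|^2-|r(p)\delta(p)|^2 .
\]
The left and right supports of an affiliated operator are equivalent, so the support of $\mu_\delta(p)$ has trace at most $2\tau(p)$. Hence $\mu_\delta(p)\to0$ in measure as $\tau(p)\to0$. Applying this to the tails of an orthogonal family gives complete additivity.
\end{proof}

\section{A volume estimate for polynomials}\label{sec3}

We write $|\cdot|$ for the Euclidean norm and $\omega_a$ for the volume of the unit ball of $\R^a$. For $I\subseteq\{1,\dots,D\}$, let $\pi_I$ be the orthogonal projection of $\R^D$ onto its coordinate subspace $\R^I$. What matters in the next result is that the constant is only exponential in the number of variables.

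\begin{proposition}\label{volume}
Let $f(X,w)$ be a real polynomial of degree at most $d$ on $\R^D\times\R^{D'}$, where $d\ge1$. Let $R\ge1$, $0<\rho\le1$ and $I\subseteq\{1,\dots,D\}$, and set
\[
T_I=\big\{(X,\pi_I\nabla_Xf(X,w)) : |X|,\,|w|,\,|\nabla_Xf(X,w)|\le R,\ \ |\nabla_wf(X,w)|\le\rho\big\}.
\]
Then, with $C=512\,d^3R^2$, the compact set $T_I\subseteq\R^D\times\R^I$ satisfies
\[
\vol(T_I)\le C^{D+D'}\rho^{|I|/4}\,\omega_{D+|I|}.
\]
\end{proposition}

\begin{proof}
Put $n=D+D'$ and $a=D+|I|$. For $u=(X,w)\in\R^n$ define
\[
\Psi(u)=(X,\pi_I\nabla_Xf(u)),\qquad\Theta(u)=(w,\rho^{-1}\nabla_wf(u)),\qquad\Gamma=(\Psi,\Theta).
\]
Thus $\Psi$ has $a$ coordinates and $\Gamma$ has at most $2n$.

\smallskip
\emph{Step 1: a manifold lying over $T_I$.} Consider the polynomial map
\[
\Lambda:\R^n\times\R^a\to\R^n,\qquad \Lambda(u,\lambda)=\nabla|\Theta|^2(u)-\Psi'(u)^{T}\lambda .
\]
By Sard's theorem it has a regular value $v$ with $|v|\le1$. The set
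\[
\Sigma=\{(u,\lambda):\Lambda(u,\lambda)=v,\ |\Gamma(u)|<4R\}
\]
is then a smooth manifold of dimension $a$, or is empty. We view $\Psi$ and $\Gamma$ as maps on $\Sigma$, and claim that $\Psi(\Sigma)$ contains almost every point of $T_I$.

By Sard's theorem again, it suffices to consider $y\in T_I$ which is a regular value of $\Psi:\R^n\to\R^a$. The fibre over $y$ contains a point $u_0$ with $|u_0|\le2R$ and $|\Theta(u_0)|^2\le2R^2$. On this fibre $X$ is constant and $|u|\le R+|\Theta(u)|$. So the function $|\Theta(u)|^2-\langle v,u\rangle$ attains its minimum on the fibre at some point $u$. Comparison with $u_0$ gives
\[
|\Theta(u)|^2\le5R^2+|\Theta(u)|,
\]
whence $|\Theta(u)|\le3R$ and $|\Gamma(u)|^2\le11R^2$. The Lagrange multiplier rule supplies $\lambda$ with $(u,\lambda)\in\Sigma$, which proves the claim. By the area formula,
\begin{equation}\label{step1}
\vol(T_I)\le\int_\Sigma\Jac\Psi,
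\end{equation}
where $\Jac$ denotes the nonnegative $a$-dimensional Jacobian along $\Sigma$.

\smallskip
\emph{Step 2: the area of $\Gamma$.} For a set $S$ of $a$ coordinates of $\Gamma$, let $\Gamma_S:\Sigma\to\R^a$ be the corresponding map. The Cauchy--Binet formula gives $\Jac\Gamma\le\sum_S\Jac\Gamma_S$, a sum of at most $4^n$ terms.

Almost every $y\in\R^a$ is a regular value of $\Gamma_S$. The preimages of such a $y$ are nondegenerate solutions of the square system $\Lambda=v$, $\Gamma_S=y$, which consists of $n+a\le3n$ equations of degree at most $2d$. By B\'ezout's theorem there are at most $(2d)^{3n}$ of them. As $\Gamma_S$ takes values in the ball of radius $4R$, the area formula yields
\begin{equation}\label{step2}
\int_\Sigma\Jac\Gamma\le4^n(2d)^{3n}(4R)^{2n}\omega_a=C^n\omega_a .
\end{equation}

\smallskip
\emph{Step 3: comparison of the Jacobians.} Fix a point $(u,\lambda)\in\Sigma$ at which $\Jac\Psi\ne0$. Inverting the differential of $\Psi|_\Sigma$ and discarding the $\lambda$-component, we obtain a linear map $L:\R^a\to\R^n$ with $\Psi'(u)L=1$. With $K=\Theta'(u)L$ we have
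\[
\Jac\Gamma=\det(1+K^TK)^{1/2}\,\Jac\Psi .
\]

Let $e\in\R^I\subseteq\R^D$. Write $L(0,e)=(X_1,w_1)$ and $L(e,0)=(X_2,w_2)$, and let $(\alpha_i,\beta_i)$ be the image of $(X_i,w_i)$ under the Hessian of $f$ at $u$. Then $X_1=0$, $\pi_I\alpha_1=e$ and $X_2=e$. The symmetry of the Hessian says that
\[
\langle\alpha_1,X_2\rangle+\langle\beta_1,w_2\rangle=\langle\alpha_2,X_1\rangle+\langle\beta_2,w_1\rangle .
\]
Since $K(0,e)=(w_1,\beta_1/\rho)$ and $K(e,0)=(w_2,\beta_2/\rho)$, it follows that
\begin{equation}\label{symp}
|e|^2=\langle\beta_2,w_1\rangle-\langle\beta_1,w_2\rangle\le\rho\,|K(0,e)|\,|K(e,0)| .
\end{equation}

Let $s$ be the number of singular values of $K$ which are at least $\rho^{-1/2}$. There is a subspace of codimension $s$ in $\R^a$ on which $|Ky|<\rho^{-1/2}|y|$ for $y\neq0$. If $2s<|I|$, this subspace contains both $(0,e)$ and $(e,0)$ for some $e\ne0$, contrary to \eqref{symp}. So $s\ge|I|/2$, and
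\[
\Jac\Psi\le\rho^{|I|/4}\Jac\Gamma
\]
everywhere on $\Sigma$. The proposition now follows from \eqref{step1} and \eqref{step2}.
\end{proof}

\section{Derivations with prescribed values}\label{sec4}

Throughout this section $M=L(\F_m)*B$, where $B$ has microstates. Our aim is the following auxiliary result.

\begin{theorem}\label{deriv}
For all $\xi_1,\dots,\xi_m\in L^0(M^e)$ there is a derivation $\delta:M\to L^0(M^e)$ with $\delta(x_j)=\xi_j$ for every $j$.
\end{theorem}

Let $F$ be a noncommutative polynomial in self-adjoint indeterminates $Y_j$, and let $y$ be a self-adjoint tuple in $M$. The partial derivative $\partial_jF(y)\in M^e$ is linear in $F$, and for a monomial it is given by
\[
\partial_jF(y)=\sum_{F=UY_jV}U(y)\otimes V(y)^{\op}.
\]
At a tuple of $N\times N$ matrices we read $U\otimes V^{\op}$ as the operator $H\mapsto UHV$ on $M_N(\mathbb{C})$, and obtain the ordinary partial derivative. This operator has trace $N^2\tr(U)\tr(V)$, where $\tr$ is the normalized trace.

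\begin{proposition}\label{range}
Let $z=(z_1,\dots,z_l)$ be a self-adjoint tuple in $M$, and let $F=(F_1,\dots,F_h)$ be self-adjoint polynomials with $F(x,z)=0$. Let $J_x\in M_{h\times m}(M^e)$ and $J_z\in M_{h\times l}(M^e)$ be the matrices of partial derivatives of $F$ at $(x,z)$ in the two groups of variables. Then $J_x=J_zW$ for some matrix $W$ over $L^0(M^e)$.
\end{proposition}

\begin{proof}
Let $Q\in M_h(M^e)$ be the kernel projection of $J_z^*$. It suffices to prove that $QJ_x=0$. Indeed, we may then take $W=J_z^*g(J_zJ_z^*)J_x$, where $g(0)=0$ and $g(t)=1/t$ for $t>0$.

Suppose that $QJ_x\neq0$. With $\Tr$ the unnormalized trace of $M_m(M^e)$, choose $0<c<1$ such that
\[
\Tr 1_{(c^2,\infty)}(J_x^*QJ_x)>c .
\]
Fix $R_0\ge3$ with $\|z_j\|\le R_0$ for all $j$.

Let $0<\rho<1$. Take a continuous function $\varphi:[0,\infty)\to[0,1]$ with $\varphi(0)=1$ and $\varphi(t)=0$ for $t\ge\rho^2/4$, and put $S=J_x^*\varphi(J_zJ_z^*)$. Since $SS^*\ge J_x^*QJ_x$, we have
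\begin{equation}\label{spec}
\Tr1_{(c^2,\infty)}(SS^*)>c .
\end{equation}

\smallskip
\emph{Step 1: matrix models.} Let $H_N$ be the real space of Hermitian $N\times N$ matrices, with inner product $\tr(UV)$. Put $D=mN^2$, and identify $H_N^m$ with $\R^D$ through an orthonormal basis. For $(X,Z)\in H_N^m\times H_N^l$, let $J_X$, $J_Z$ and $S_{X,Z}$ be defined by the same formulas as $J_x$, $J_z$ and $S$. As the $F_i$ are self-adjoint, these operators are complexifications of real linear maps between spaces of Hermitian tuples. Their singular values are the same over $\R$ and over $\mathbb{C}$.

Call $X\in H_N^m$ \emph{good} if there is $Z\in H_N^l$ such that
\begin{enumerate}
\item[(i)] all $X_j$ and $Z_j$ have operator norm at most $R_0$;
\item[(ii)] $|F(X,Z)|\le\rho/2$;
\item[(iii)] $S_{X,Z}$ has more than $cN^2$ singular values greater than $c$.
\end{enumerate}
Given (i), conditions (ii) and (iii) hold whenever sufficiently many mixed moments of $(X,Z)$ are sufficiently close to those of $(x,z)$, uniformly in $N$. This is clear for (ii). For (iii), use \eqref{spec} to choose a continuous $\psi$ with $0\le\psi\le1_{(c^2,\infty)}$ and $\Tr\psi(SS^*)>c$, approximate $\varphi$ and $\psi$ uniformly by polynomials, and apply the trace formula preceding the proposition.

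Now let $X$ be an $m$-tuple of independent GUE matrices, so that $X$ has density
\[
(N^2/2\pi)^{D/2}\exp(-N^2|X|^2/2).
\]
By Kaplansky's density theorem, each $z_j$ is arbitrarily close in $2$-norm to a self-adjoint polynomial $P_j(x,y)$ of norm at most $R_0$, where $y$ is a finite self-adjoint tuple in $B$. Let $Y^{(N)}$ be microstates for $y$. By Voiculescu's asymptotic freeness theorem \cite{Voi98}, \cite[Section 5.4]{AGZ}, the mixed moments of $(X,Y^{(N)})$ converge in probability to those of $(x,y)$. Also $\|X_j\|\le3$ with probability tending to one.

Put $Z_j=\theta(P_j(X,Y^{(N)}))$, where $\theta$ is the truncation of $\R$ to $[-R_0,R_0]$. The moments of $(X,Z)$ converge in probability to those of $(x,P(x,y))$. Hence, for a suitable choice of the $P_j$ and all large $N$, the tuple $X$ is good on a Borel set $\Omega$ of probability at least $1/2$. Fix such an $N$. From the formula for the density and the inequality $\omega_D\le(2\pi e/D)^{D/2}$ we get
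\begin{equation}\label{good}
\vol(\Omega)\ge\tfrac12(2\pi/N^2)^{D/2}\ge4^{-D}\omega_D .
\end{equation}

\smallskip
\emph{Step 2: comparison of volumes.} For $w=(Z,q)\in H_N^l\times H_N^h$ let
\[
f(X,w)=\sum_{i=1}^h\tr\big(q_iF_i(X,Z)\big).
\]
The degree of this real polynomial is bounded in terms of $F$ alone, and
\[
\nabla_Xf=J_X^*q,\qquad\nabla_wf=\big(J_Z^*q,\,F(X,Z)\big).
\]
Let $X\in\Omega$, with $Z$ as in (i)--(iii), and take $q=\varphi(J_ZJ_Z^*)q'$ with $q'\in H_N^h$ and $|q'|\le1$. Then $|J_Z^*q|\le\rho/2$, so that $|\nabla_wf|\le\rho$, and $\nabla_Xf=S_{X,Z}\,q'$. Moreover $|X|$, $|w|$ and $|\nabla_Xf|$ are bounded by a number $R\ge1$ which depends only on $F$, $m$, $l$ and $R_0$. Form the sets $T_I$ of Proposition~\ref{volume} with these data.

Put $k=\lceil cN^2\rceil$. By (iii), $k\le D$, and the vectors $S_{X,Z}\,q'$ cover the ball of radius $c$ in some $k$-dimensional subspace $E\subseteq\R^D$. By the Cauchy--Binet formula, the squared Jacobians of the maps $\pi_I|_E$ with $|I|=k$ add up to $1$, so the Jacobians add up to at least $1$. The sections of the sets $T_I$ over $X$ therefore have total $k$-dimensional volume at least $c^k\omega_k$. Integrating over $\Omega$, and using \eqref{good} and $\omega_D\omega_k\ge\omega_{D+k}$, we obtain
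\[
\sum_{|I|=k}\vol(T_I)\ge(c/4)^D\,\omega_{D+k}.
\]
By Proposition~\ref{volume}, the same sum is at most $2^DC^{(m+l+h)N^2}\rho^{k/4}\omega_{D+k}$. Taking $N^2$-th roots,
\[
(c/8)^m\le C^{m+l+h}\rho^{c/4}.
\]
Neither $c$ nor $C$ depends on $\rho$, so this is false for small $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deriv}]
We must solve the following system of left linear equations over $L^0(M^e)$, in the unknowns $\delta(a)$, $a\in M$:
\begin{gather*}
\delta(\lambda a+b)-\lambda\delta(a)-\delta(b)=0,\qquad
\delta(ab)-\ell(a)\delta(b)-r(b)\delta(a)=0,\\
\delta(x_j)=\xi_j .
\end{gather*}

Consider first a finite subsystem. For each $a$ which occurs in it, introduce self-adjoint indeterminates $Z_a'$ and $Z_a''$, to be evaluated at the real and imaginary parts of $a$. Let $z$ be the tuple of all these parts, and put $Z_a=Z_a'+iZ_a''$. To the three kinds of equation correspond the polynomials
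\[
Z_{\lambda a+b}-\lambda Z_a-Z_b,\qquad Z_{ab}-Z_aZ_b,\qquad Z_{x_j}-X_j,
\]
which vanish at $(x,z)$. Let $F$ list their real and imaginary parts.

Take $W$ from Proposition~\ref{range} and put $\zeta=-W\xi$, so that $J_x\xi+J_z\zeta=0$. For a polynomial $P$ set
\[
\mathcal{D}P=\sum_j\partial_{X_j}P(x,z)\,\xi_j+\sum_j\partial_{Z_j}P(x,z)\,\zeta_j .
\]
The map $\mathcal{D}$ is linear, vanishes on the $F_i$, and satisfies
\[
\mathcal{D}(PP')=\ell(P(x,z))\,\mathcal{D}P'+r(P'(x,z))\,\mathcal{D}P .
\]
Hence $\delta(a)=\mathcal{D}Z_a$ solves the subsystem.

Now regard the left hand sides of all the equations as elements of the free left $L^0(M^e)$-module on the unknowns. Since each finite subsystem is solvable, sending every left hand side to its right hand side defines a homomorphism from the submodule they generate into $L^0(M^e)$. By self-injectivity it extends to the free module, and the extension is the required solution.
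\end{proof}

\section{Measures with no additive extension}\label{sec5}

\subsection{Short integer combinations of projections}

We use the theorem of Fack and de la Harpe \cite{FH} that every element of trace zero in a II$_1$ factor is a sum of ten commutators. The passage from commutators to projections is a familiar one. We include it because we need integer coefficients, and a number of distinct projections which does not depend on the norm.

\begin{lemma}\label{short}
Let $h$ be a self-adjoint element of trace zero in a {\rm II}$_1$ factor. There are a positive integer $n$ and projections $q_i^+,q_i^-$ such that
\[
h=n\sum_{i=1}^{65}(q_i^+-q_i^-).
\]
\end{lemma}

\begin{proof}
Write the factor as the algebra of $2\times2$ matrices over a II$_1$ factor. A matrix with zero diagonal is a sum of two elements of square zero. The matrix
\[
\begin{pmatrix}ab&a\\-bab&-ba\end{pmatrix}
\]
has square zero, so $\diag(ab,-ba)$ is a sum of three such elements. In particular this holds for $\diag(a,-a)$, and therefore $\diag(ab-ba,0)$ is a sum of six. Now $h$ is the sum of its off-diagonal part, of $\diag(-h_{22},h_{22})$, and of $\diag(h_{11}+h_{22},0)$, where $h_{11}+h_{22}$ has trace zero. Thus $h$ is a sum of $2+3+60=65$ elements of square zero.

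Taking real parts, we can write $h=n\sum_{i=1}^{65}(w_i+w_i^*)$ with $w_i^2=0$ and $\|w_i\|\le1$, for a large integer $n$. It remains to show that $w+w^*$ is a difference of projections when $w$ is a contraction of square zero. In the polar decomposition $w=vs$, the projections $v^*v$ and $vv^*$ are orthogonal. In the $2\times2$ matrix algebra determined by $v$, put $c=(1-s^2)^{1/2}$ and
\[
q^\pm=\frac12\begin{pmatrix}1+c&\pm s\\\pm s&1-c\end{pmatrix}.
\]
These are projections, and $q^+-q^-=w+w^*$.
\end{proof}

\subsection{Proofs of the main results}

Let $M$ be as in Theorem~\ref{main1}. Taking $k\ge2$ large in \eqref{comp1} or \eqref{comp2}, we may write
\[
M=M_k(M_0),\qquad M_0=L(\F_{1042})*B,
\]
where $B$ has microstates. Let $E_{ij}$ be the scalar matrix units. We identify $M^e$ with $M_k(\mathbb{C})\otimes M_k(\mathbb{C})^{\op}\otimes M_0^e$. A derivation $\delta:M_0\to L^0(M_0^e)$ gives a map
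\[
\Delta:M\to L^0(M^e),\qquad\Delta(a)=\sum_{i,j}E_{i1}\otimes E_{1j}^{\op}\otimes\delta(a_{ij}).
\]
Checking on matrices with one nonzero entry shows that $\Delta$ is a derivation. Clearly $\Delta(a)=0$ if and only if $\delta$ annihilates all the entries of $a$. If $\delta$ is inner and implemented by $\eta$, then $\Delta$ is implemented by $\sum_iE_{i1}\otimes E_{1i}^{\op}\otimes\eta$.

\begin{proposition}\label{key}
There are a derivation $\delta:M_0\to L^0(M_0^e)$ and two finite families $(e_i)$, $(f_i)$ of projections in $M$, of the same length and with the same sum, such that
\[
\sum_i\mu_\Delta(e_i)\ne0\qquad\text{and}\qquad\mu_\Delta(f_i)=0\ \text{ for all }i.
\]
\end{proposition}

\begin{proof}
For $1\le j\le521$ put
\[
t_j=x_{2j-1}+ix_{2j},\qquad b_j=(1+t_j^*t_j)^{-1},\qquad v_j=E_{11}+t_jE_{21},
\]
and let $p_j=v_jb_jv_j^*$ be the projection onto the graph of $t_j$. It lies in the upper left corner $M_2(M_0)$ of $M$, it is equivalent to $E_{11}$, and $p_jv_j=v_j$. Applying Lemma~\ref{short} in this corner to $\sum_j(p_j-E_{11})$, we get
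\begin{equation}\label{relation}
\sum_{j=1}^{521}p_j+n\sum_{i=1}^{65}q_i^-=521\,E_{11}+n\sum_{i=1}^{65}q_i^+ .
\end{equation}
Let $(e_i)$ and $(f_i)$ list the projections on the left and on the right, with multiplicity.

We next choose the derivation. By Theorem~\ref{deriv} there are derivations $\delta_j:M_0\to L^0(M_0^e)$ which send $x_{2j-1}$ to $1/2$, $x_{2j}$ to $i/2$, and the other semicircular generators to $0$. For $\xi\in L^0(M_0^e)^{521}$, the derivation $\delta(a)=\sum_j\delta_j(a)\xi_j$ satisfies
\[
\delta(t_j)=0,\qquad\delta(t_j^*)=\xi_j .
\]
Let $a_1,\dots,a_{520}$ be the entries of the $130$ matrices $q_i^\pm\in M_2(M_0)$. Add a zero row to the $520\times521$ matrix $(\delta_j(a_i))$. The resulting square matrix is affiliated with a finite von Neumann algebra, and its left support is not $1$. Hence its kernel projection is nonzero. Let $\xi$ be a nonzero column of that projection. Then $\delta(a_i)=0$ for all $i$, and consequently
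\[
\Delta(q_i^\pm)=\Delta(E_{11})=\Delta(v_j)=0 .
\]
In particular $\mu_\Delta$ vanishes at $E_{11}$ and at every $q_i^\pm$.

It remains to evaluate $\mu_\Delta(p_j)$. Applying $\Delta$ to $p_jv_j=v_j$ gives $r(v_j)\Delta(p_j)=0$. Since $r(p_j)=r(b_jv_j^*)r(v_j)$, we get $r(p_j)\Delta(p_j)=0$. Applying $\Delta$ to $p_j^2=p_j$ now gives $\ell(p_j)\Delta(p_j)=\Delta(p_j)$. By \eqref{defmu},
\[
\mu_\Delta(p_j)=\Delta(p_j)^*\Delta(p_j)\ge0 .
\]
If $\Delta(p_j)=0$, then $\delta$ annihilates the entries $b_j$ and $b_jt_j^*$ of $p_j$. In that case $\ell(b_j)\xi_j=0$, and so $\xi_j=0$. As $\xi\ne0$, at least one of the positive operators $\mu_\Delta(p_j)$ is nonzero, and hence so is their sum.
\end{proof}

For the rest of the paper, $\delta$, $\Delta$, $(e_i)$ and $(f_i)$ are as in Proposition~\ref{key}.

\begin{proof}[Proof of Theorem~\ref{main1}]
Choose a $\mathbb{Q}$-linear map $\chi:L^0(M^e)\to\mathbb{Q}$ which takes the value $1$ at $\sum_i\mu_\Delta(e_i)$. By Proposition~\ref{measure}, $\nu=\chi\circ\mu_\Delta$ is a measure, and it has the stated values.
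\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The restriction of $\Delta$ to $\Proj(M)$ is an extendable measure. It is completely additive, because $\Delta(p)=\ell(p)\Delta(p)+r(p)\Delta(p)$ has left support of trace at most $2\tau(p)$. By Lemma~\ref{abelian}, $\Delta$ is continuous on each abelian von Neumann subalgebra. Propositions~\ref{measure} and~\ref{key} therefore show that both $\mu_\Delta$ and $\mu_\Delta+\Delta$ have all the required properties, except possibly unboundedness.

Suppose that both are bounded. Then $\Delta$ is bounded on $\Proj(M)$. Evaluating it at the projections
\[
\tfrac12(E_{11}+E_{22}+uE_{21}+u^*E_{12}),
\]
we see that $\delta$ is bounded on the unitaries $u$ of $M_0$. Every contraction is half the sum of four unitaries, so $\delta$ is continuous from the norm to the measure topology. By the theorem of Popa and Vaes \cite{PV}, such a derivation is inner. Then $\Delta$ is inner and $\mu_\Delta$ is extendable, contrary to Proposition~\ref{key}. So one of the two measures is unbounded.
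\end{proof}

The same construction applies to the form of Gleason's theorem which concerns quasi-linear functionals.

\begin{corollary}
Let $M$ be as in Theorem~\ref{main1}. There is a function $M_{sa}\to\R$ which is real linear on the self-adjoint part of every abelian von Neumann subalgebra, but is not additive.
\end{corollary}

\begin{proof}
For $a\in M_{sa}$, use Lemma~\ref{abelian} to choose $\eta$ with $\Delta(a)=\ad(a)\eta$, and set $\zeta(a)=\eta^*\ad(a)\eta$. If $\eta'$ is another choice, then, since $\ad(a)$ is self-adjoint,
\[
\eta^*\ad(a)\eta=\eta^*\ad(a)\eta'=\eta'^*\ad(a)\eta' .
\]
So $\zeta$ is well defined. It is real linear on abelian subalgebras by Lemma~\ref{abelian}, and it extends $\mu_\Delta$ by \eqref{inner}. Now compose $\zeta$ with a real linear functional which does not vanish at $\sum_i\mu_\Delta(e_i)$.
\end{proof}

Our method needs derivations which are not inner, and it does not determine which II$_1$ factors carry non-extendable measures. In particular, it leaves the following questions open.

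\begin{problem}
Is every measure on the projections of the hyperfinite {\rm II}$_1$ factor extendable?
\end{problem}

\begin{problem}
Let $M$ be a {\rm II}$_1$ factor and $\delta:M\to L^0(M^e)$ a derivation. If $\mu_\delta$ is extendable, must $\delta$ be inner?
\end{problem}

\beg\end{document}
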